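\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\on}{\operatorname}
\newcommand{\Ed}{\on{Ed}}
\newcommand{\even}{{\on{even}}}
\newcommand{\rat}{{\on{rat}}}
\newcommand{\free}{{\on{free}}}
\newcommand{\la}{\langle\!\langle}
\newcommand{\ra}{\rangle\!\rangle}
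\newcommand{\qu}{/\kern-.7ex/}

\begin{document}

\title[Quantum Lefschetz in higher genus]{Quantum Lefschetz in higher genus and\\ the holomorphic anomaly equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Feynman rules conjectured by Bershadsky, Cecotti, Ooguri, and Vafa \cite{bcov}, in every genus, for Calabi-Yau threefolds that are complete intersections of nef divisors in an arbitrary Fano manifold and have the same second cohomology as that manifold. It follows that the Gromov-Witten potentials are polynomials in finitely many genus zero generators and satisfy the holomorphic anomaly equations, with a finite-dimensional ambiguity in each genus. The proof is by localization on a master space that is a Fano orbifold. As an application we extend abelianization and quantum Lefschetz to higher genus, up to this ambiguity, for Calabi-Yau threefolds in non-abelian git quotients such as Grassmannians.
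\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Quantum Lefschetz in higher genus}

This paper determines the structure of the higher genus Gromov-Witten potentials of Calabi-Yau complete intersections in Fano manifolds. In genus zero, the invariants of a complete intersection in a git quotient are computed by combining abelianization with the quantum Lefschetz principle, see Gonz\'alez-Woodward \cite{gw} and \cite{bck}, \cite{cks}, \cite{cg}, \cite{webb}. Neither principle extends to higher genus as it stands. The Euler class formula behind quantum Lefschetz fails from genus one on. A higher genus version of abelianization is asked for by Coates-Lutz-Shafi \cite{cls}, but the abelian counterpart of a Calabi-Yau threefold is typically a Calabi-Yau of larger dimension, whose spaces of unmarked maps of genus $g\ge 2$ have negative expected dimension. What should replace these principles was predicted by Bershadsky-Cecotti-Ooguri-Vafa \cite{bcov}: the genus zero theory and the potentials of genus less than $g$ determine the genus $g$ potential up to a rational function. We prove this prediction.

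The setting is the following. Cohomology has rational coefficients, and the \emph{degree} of a class is half its cohomological degree. Let $Y$ be a Fano manifold. Let $L_1,\ldots,L_c$ be nef line bundles, identified with their first Chern classes, such that $L_1+\cdots+L_c=c_1(Y)$. Let $s_i$ be sections of $L_i$ whose zero divisors are smooth and meet transversally, and let $Z$ be their common zero set. We assume that
\begin{equation}\label{hyp}
Z \text{ is a connected threefold},\qquad H^1(Z)=0,\qquad H^2(Y)\xrightarrow{\ \sim\ }H^2(Z).
\end{equation}
This is automatic if the $L_i$ are ample and $\dim Y=c+3$. Let $\chi$ be the Euler characteristic of $Z$.

Fix a basis $p_1,\ldots,p_h$ of $H^2(Y,\Z)$ and put $x^\beta=\prod_a x_a^{p_a\cdot\beta}$ and $\theta_a=x_a\partial/\partial x_a$. Let $\FF\supset\Q(x)$ be the fraction field of the ring of formal series supported on the Mori cone of $Y$. The small $J$-function of $Y$ has coefficients $J_{Y,0}=1$ and $J_{Y,\beta}=\on{ev}_*\big([\Mb_{0,1}(Y,\beta)]^{\on{vir}}/z(z-\psi)\big)$. The \emph{$I$-function} and \emph{mirror map} of $Z$ are
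\begin{gather}
I=\sum_\beta x^\beta J_{Y,\beta}|_Z\prod_{i=1}^c\prod_{j=1}^{L_i\cdot\beta}(L_i+jz)=I_0+\frac{I_1}{z}+O(z^{-2}),\label{ifun}\\
t=\sum_a t^ap_a=\sum_a p_a\log x_a+I_1/I_0. \notag
\end{gather}
Let $F_g(t)$ be the genus $g$ Gromov-Witten potential of $Z$, including its classical terms. Let $\star_t$ be the quantum product. The operators
$$\nabla_a=\theta_a+(\theta_at)\star_t$$
define a flat connection on $H^\even(Z)\otimes\FF$ preserving the symplectic form $\langle v,v'\rangle=(-1)^{\deg v'}\int_Z vv'$. Put $p_0=-\one$, and complete $p_0,\ldots,p_h$ to a Darboux basis by classes $p^0,\ldots,p^h\in H^6(Z)\oplus H^4(Z)$ with $\langle p_i,p^j\rangle=\delta_i^j$.

Let $\omega=I_0\one$, and let $\cV$ be the $\Q(x)$-span of $\omega$ and its iterated covariant derivatives. By genus zero quantum Lefschetz, $\cV$ is the Picard-Fuchs module of $I$. We will see in Proposition \ref{pf} that $\cV$ is a symplectic vector space over $\Q(x)$ with $\cV\otimes\FF=H^\even(Z)\otimes\FF$. The vectors $\omega,\nabla_1\omega,\ldots,\nabla_h\omega$ span a Lagrangian subspace of $\cV$. Choose any Lagrangian complement $\cW\subset\cV$. Then $\cW\otimes\FF$ has a unique basis of the form
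\begin{equation}\label{prop}
p^i+\sum_{j=0}^hE^{ij}p_j,\qquad 0\le i\le h,\qquad E^{ij}=E^{ji}\in\FF .
\end{equation}
The functions $E^{ij}$ are the \emph{propagators}. This description of them follows \cite{abk}, \cite{ci}.

The \emph{vertices} $F_{g;A}$ are indexed by unordered lists $A$ of elements of $\{0,\ldots,h\}$ with $2g-2+|A|>0$. If $A=a_1\ldots a_n$ contains no zero then $F_{g;A}=\partial^nF_g/\partial t^{a_1}\cdots\partial t^{a_n}$. The other vertices are defined by
\begin{equation}\label{dil}
F_{g;A0}=(2g-2+|A|)F_{g;A},\qquad F_{1;0}=\frac{\chi}{24}-1,\qquad F_{0;ij0}=0.
\end{equation}
For $g\ge2$ define the \emph{Feynman sum}
\begin{equation}\label{fsum}
f_g=I_0^{2-2g}\sum_\Gamma\frac1{|\on{Aut}\Gamma|}\sum_{\text{labels}}\ \prod_{\text{vertices }v}F_{g(v);A(v)}\prod_{\text{edges }e}E^{i(e)j(e)} .
\end{equation}
Here $\Gamma$ runs over the connected stable graphs of genus $g$ without legs, each half-edge is labelled by an element of $\{0,\ldots,h\}$, and $A(v)$ is the list of labels at $v$. The graph without edges contributes $I_0^{2-2g}F_g$, and the others involve only lower genera. Our main result is the following:

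\begin{theorem}\label{main} {\rm (Feynman rules)} Let $Z$ be a Calabi-Yau complete intersection of nef divisors in a Fano manifold, satisfying \eqref{hyp}. For any choice of $\cW$:
\begin{enumerate}
\item[(a)] The Feynman sum $f_g$ is a rational function of $x$ for every $g\ge2$.
\item[(b)] There exist a non-zero polynomial $\delta(x)$ and an integer $m$, independent of $g$, such that $\delta^{g-1}f_g$ is a polynomial of degree at most $m(g-1)$.
\end{enumerate}
In particular $F_g$ is determined by the potentials of lower genus together with $O(g^h)$ invariants of genus $g$.
\end{theorem}

A stronger statement, for cohomology classes on $\Mb_{g,n}$, is Theorem \ref{cycles} below. We do not determine the smallest $\delta$ and $m$, and we do not address the conifold gap conjecture of \cite{hkq}.

For the quintic, the genus one prediction was proved by Zinger \cite{zi}. The results in all genera, with explicit degree bounds, are due to Chang-Guo-Li \cite{cgl1}, \cite{cgl2}, using mixed spin fields, and Guo-Janda-Ruan \cite{gjr}, using logarithmic gauged linear sigma models. The first method was extended to hypersurfaces in weighted projective spaces by Lei \cite{lei}. Anomaly equations for local and for elliptically fibered threefolds are studied in \cite{lp}, \cite{op}. We know of no earlier proof for a general Fano ambient space, nor for the threefolds of Example \ref{grass} below.

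Our proof uses only stable maps. We realize $Z$ as a fixed component of a $\C^\times$-action on a master space $X$. Localization on the deformation to the normal cone was applied to hypersurfaces in higher genus by Fan-Lee \cite{fl}, but in the Calabi-Yau case that space is not Fano. Taking a square root of one of its fixed divisors makes it a Fano orbifold, whose Gromov-Witten classes are polynomials in the Novikov variables. The plan of deducing the Feynman rules from a polynomial theory and an $R$-matrix is that of \cite{cgl1}, \cite{cgl2}. Two further observations free it from explicit computation. First, the quantum connection of $X$ splits along the fixed components over the field of rational functions. So the other fixed components, which include $Y$, can be discarded without knowing their invariants. Second, the untwisted theory of $Z$ is the lowest degree part of the summand that remains, and taking lowest degree parts preserves rationality.

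\subsection{Applications to the holomorphic anomaly}

The first application is the polynomial structure conjectured by Yamaguchi-Yau \cite{yy} and, for several parameters, by Alim-L\"ange \cite{al}. The covariant derivatives of the potentials in the coordinates $\log x_a$ are
$$\cF_{g;a_1\ldots a_n}=I_0^{2-2g}\sum_{b_1,\ldots,b_n\ge1}(\theta_{a_1}t^{b_1})\cdots(\theta_{a_n}t^{b_n})F_{g;b_1\ldots b_n}.$$
For example $C_{abc}=\cF_{0;abc}$ are the Yukawa couplings. Put $K_a=-\theta_a\log I_0$. Let $S^{ij}$ be the components of the tensor $-\sum E^{ij}p_i\otimes p_j$ in the basis
$$e_0=I_0p_0,\qquad e_a=I_0\,\theta_at .$$
Give $K_a,S^{ab},S^{a0},S^{00}$ the weights $1,1,2,3$, where $a,b\ge1$.

\begin{theorem}\label{hae} {\rm (Finite generation and anomaly equations)} Let $Z$ be as in Theorem \ref{main}. The subring of $\FF$ generated over $\Q(x)$ by the $S^{ij}$ and $K_a$ is closed under the derivations $\theta_a$. There exist polynomials $P_{g;A}(S,K)$ over $\Q(x)$, of weighted degree at most $3g-3+|A|$, that specialize to $\cF_{g;A}$ and for fixed $K$ satisfy
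\begin{equation}\label{heat}
dP_{g;A}=\frac12\sum_{i,j=0}^h\Big(P_{g-1;Aij}+\sum_{\substack{g_1+g_2=g\\ A_1\sqcup A_2=A}}P_{g_1;A_1i}P_{g_2;A_2j}\Big)dS^{ij}.
\end{equation}
Here unstable terms are omitted and the index $0$ is interpreted by the rules \eqref{dil}. For $g\ge2$ the polynomial $P_{g;\emptyset}$ depends only on the components of $S$ in the basis $e_0,\,e_a+K_ae_0$. In genus one,
\begin{equation}\label{gone}
\theta_aF_1-\frac12\sum_{b,c\ge1}C_{abc}S^{bc}+\Big(\frac\chi{24}-1\Big)K_a\in\Q(x).
\end{equation}
\end{theorem}

\begin{example}\label{onepar} {\rm (One-parameter models)} Suppose that $h=1$. Write $C=C_{111}$, $\gamma=\theta\log(\theta t)$ and $B_k=\theta^kI_0/I_0$. Put $\sigma=\nabla^2\omega/C$ and $\kappa=\langle\sigma,\nabla\sigma\rangle\in\Q(x)$, and let $\cW$ be the span of $\sigma$ and $\nabla\sigma+\kappa\nabla\omega$. Then
$$S^{11}=-\frac{\gamma+2B_1}{C},\qquad S^{10}=\frac{B_2}{C},\qquad S^{00}=\frac{B_3-(B_1+\theta\log C)B_2}{C}+\kappa B_1.$$
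Hence $I_0^{2-2g}F_g\in\Q(x)[\gamma,B_1,B_2,B_3]$ for all $g\ge2$. For the quintic these are, up to sign and normalization, the propagators of \cite{yy}, \cite{cgl2}.
\end{example}

\subsection{Applications to git quotients}

The second application is to ambient spaces whose $J$-functions are known. For a divisor class $D$ and a degree $d$ define
\begin{equation}\label{bracket}
[D]_d=\frac{\prod_{j\le D\cdot d}(D+jz)}{\prod_{j\le0}(D+jz)},\qquad j\in D\cdot d+\Z .
\end{equation}
Let $Y=V\qu G$ be a projective git quotient of a representation of a connected reductive group. Suppose that the action on the semistable locus is free, the unstable locus has codimension at least two, and $c_1(Y)$ is at least $2$ on every non-zero quasimap class. Abelianization \cite{gw}, \cite{webb} and the mirror theorem \cite{ck} give
\begin{equation}\label{abel}
J_{Y,\beta}=\sum_{d\mapsto\beta}\ \prod_{\alpha}[\alpha]_d\prod_\mu[\mu]_d^{-1}.
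\end{equation}
Here $d$ runs over the coweights lifting $\beta$, $\alpha$ over the roots, and $\mu$ over the weights of $V$. Theorem \ref{main} then has the following consequence.

\begin{corollary} {\rm (Abelianization in higher genus)} Let $Z\subset V\qu G$ be a Calabi-Yau complete intersection as in Theorem \ref{main}. Its potentials $F_g$, $g\ge2$, are obtained recursively from \eqref{fsum}, with mirror map and propagators computed from the abelian series \eqref{abel}, \eqref{ifun}, and with $O(g^h)$ undetermined constants in genus $g$.
\end{corollary}

\begin{example}\label{grass} {\rm (Grassmannians)} For $Y=\on{Gr}(k,n)$, with $H_1,\ldots,H_k$ the Chern roots of the dual tautological bundle, \eqref{abel} is the formula of \cite{bck}:
$$J_{Y,d}=(-1)^{(k-1)d}\sum_{d_1+\cdots+d_k=d}\frac{\prod_{i<j}(H_i-H_j+(d_i-d_j)z)}{\prod_{i<j}(H_i-H_j)\prod_{i}\prod_{l=1}^{d_i}(H_i+lz)^n}.$$
The results above apply to the threefolds of \cite{bcks}: those of multidegree $(1,1,3)$ and $(1,2,2)$ in $\on{Gr}(2,5)$, $(1,1,1,1,2)$ in $\on{Gr}(2,6)$, $(1^7)$ in $\on{Gr}(2,7)$ and $(1^6)$ in $\on{Gr}(3,6)$. This proves the anomaly equations assumed in the computations of Hosono-Konishi \cite{hk} and Haghighat-Klemm \cite{hak}.
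\end{example}

\begin{example} {\rm (Several parameters)} Theorems \ref{main} and \ref{hae} apply to every smooth anticanonical divisor in a Fano fourfold, for instance in a product of two del Pezzo surfaces. They also apply to the general complete intersections satisfying \eqref{hyp} in products of projective spaces, smooth toric Fano varieties, and flag varieties of any Lie type.
\end{example}

\section{Localization for cohomological field theories}

In this section we recall the Givental formalism and use it to express the equivariant Gromov-Witten classes of an orbifold in terms of those of its fixed locus.

\subsection{Change of frame}

Let $H$ be a finite-dimensional super vector space with an even non-degenerate pairing $\eta$. A \emph{cohomological field theory} on $H$ is a collection of supersymmetric maps $\Omega_{g,n}:H^{\otimes n}\to H(\Mb_{g,n})$, $2g-2+n>0$, satisfying the gluing axioms. We do not require a unit. Throughout the paper, \emph{a series $f(z)\in H[[z]]$ inserted at the $i$-th marking means $f(-\psi_i)$.}

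A \emph{frame} is an even isomorphism $G:H'[[z]]\to H[[z]]$, where $(H',\eta')$ is a second such space, with $\eta(G(-z)v,G(z)v')=\eta'(v,v')$. Its \emph{edge tensor} is
$$\Ed(G)=\frac{(G(z)\otimes G(z'))\,\eta'^{-1}-\eta^{-1}}{z+z'}.$$
The theory $G^*\Omega$ on $H'$ is defined by a sum over stable graphs $\Gamma$, weighted by $1/|\on{Aut}\Gamma|$. One places $\Omega$ at each vertex, $Gv_i$ at the $i$-th leg and $\Ed(G)$ at each edge, and pushes forward by the gluing map. This is Givental's action of $R=G^{-1}$, see \cite[Section 2]{ppz}. It has the following properties:
\begin{itemize}
\item $G^*\Omega$ is a cohomological field theory, and $(GG')^*=G'^*G^*$.
\item If $\Omega$ has a unit of the form $Gv$ with $v\in H'$, then $v$ is a unit for $G^*\Omega$.
\item The action commutes with the rescalings $\eta\mapsto s\eta$, $\Omega_{g,n}\mapsto s^{1-g}r^{2-2g-n}\Omega_{g,n}$.
\end{itemize}

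\subsection{Descendants and ancestors}

Consider the Gromov-Witten theory, possibly equivariant or twisted, of a smooth projective Deligne-Mumford stack \cite{agv}. The state space $H$ is Chen-Ruan cohomology, with dual bases $\phi_\mu,\phi^\mu$, and the classes $\psi_i$ are those of the coarse curve. Let $\Lambda$ be the completed Novikov ring and $\Lambda_+$ its maximal ideal. For an even \emph{background} $\epsilon\in H\otimes\Lambda_+[[z]]$ put
$$\la f_1,\ldots,f_n\ra_\epsilon=\sum_{d,k}\frac{q^d}{k!}\langle f_1,\ldots,f_n,\epsilon,\ldots,\epsilon\rangle_{0,n+k,d}.$$
An entry $*_z$ means that we insert $\phi^\mu/(z-\psi)$, multiply by $\phi_\mu$ and sum over $\mu$.

Let $u$ be a background independent of $z$. Denote by $\Omega^u$ the Gromov-Witten classes with background $u$, and by
$$M_uv=v+\la v,*_z\ra_u$$
the fundamental solution. It satisfies $\eta(M_u(-z)v,M_u(z)v')=\eta(v,v')$ and
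\begin{equation}\label{twopt}
zM_u\one=z\one+u+\la *_z\ra_u,\qquad \la *_z,*_{z'}\ra_u=\Ed(M_u).
\end{equation}
For an equivariant divisor class $D$ let $\partial_Dq^d=(D\cdot d)q^d$. The quantum differential equation and the divisor equation give
\begin{equation}\label{qde}
(z\partial_D+D)\circ M_u=M_u\circ\nabla^u_D,\qquad \nabla^u_D=z\partial_D+(D+\partial_Du)\star_u .
\end{equation}

Suppose now that the group acts trivially on the target, so that the classes $\psi_i$ are nilpotent. Write $[\,\cdot\,]_+$ for the part of a series with non-negative powers of $z$. We use two standard facts, see \cite{km}, \cite{gi}, \cite[Appendix 2]{cg}, \cite[Appendix B]{ccit1}, \cite{ts}.
\begin{enumerate}
\item[(F1)] {\rm (Ruling of the cone)} For each background $\epsilon$ there are unique $u\in H\otimes\Lambda_+$ and $\nu\in\one+H\otimes\Lambda_+[[z]]$ with $z\one+\epsilon+\la *_z\ra_\epsilon=zM_u\nu$. The two-point functions with backgrounds $\epsilon$ and $u$ agree, and
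$$f+\la f,*_z\ra_\epsilon=M_u[M_u^{-1}f]_+ .$$
\item[(F2)] {\rm (Ancestor-descendant relation)} For $2g-2+n>0$, the virtual class with descendant insertions $f_1,\ldots,f_n$ and background $u$ pushes forward to the class $\Omega^u_{g,n}([M_u^{-1}f_1]_+,\ldots,[M_u^{-1}f_n]_+)$ on $\Mb_{g,n}$.
\end{enumerate}
With $u,\nu$ as in (F1), put $T=z(\nu-\one)$ and define the translated cohomological field theory
$$\Omega^{u,\nu}_{g,n}(v_1,\ldots,v_n)=\sum_{k\ge0}\frac1{k!}\pi_{k*}\Omega^u_{g,n+k}(v_1,\ldots,v_n,T,\ldots,T),$$
where $\pi_k$ forgets the last $k$ markings. The sum converges $\Lambda_+$-adically.

\begin{lemma}\label{anc} The statement {\rm (F2)} holds for the background $\epsilon$, with $\Omega^{u,\nu}$ in place of $\Omega^u$.
\end{lemma}

\begin{proof} Write $\epsilon=u+(\epsilon-u)$ and apply (F2), treating the points that carry $\epsilon-u$ as markings. By (F1) and \eqref{twopt}, $M_uT=\epsilon-u+O(z^{-1})$. Hence $[M_u^{-1}(\epsilon-u)]_+=T$. Since $T$ is divisible by $z$, the classes $\psi_1,\ldots,\psi_n$ on $\Mb_{g,n+k}$ may be replaced by their pull-backs from $\Mb_{g,n}$.
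\end{proof}

\subsection{The localization formula}

Let $\C^\times$ act on a smooth projective Deligne-Mumford stack $X$, with fixed locus $X_0$ and equivariant parameter $\lambda$. Set $\lambda=1$. Restriction identifies the equivariant state space $(H,\eta)$ of $X$ with the state space of $X_0$, twisted by the inverse Euler class of its normal bundle. Fix a background $\tau$ for $X$, independent of $z$, and write $\Omega^X,M^X,\nabla^X$ for the corresponding objects. Symbols decorated with $u$ or $\epsilon$ refer to the twisted theory of $X_0$. The Novikov coefficients of $M^X$ are rational in $z$, and we expand them at $z=0$.

The next result is due to Givental \cite{gi} for isolated fixed points and orbits, and to Coates-Givental-Tseng \cite{cgt} for toric bundles. Their argument needs no knowledge of the orbits, and we include it in that form.

\begin{theorem}\label{loc} {\rm (Localization as a change of frame)} There exist $u\in H\otimes\Lambda_+$ and a frame $U$ over $\Lambda$ such that
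$$M^X=M_uU,\qquad U\circ\nabla^X_D=\nabla^u_D\circ U,\qquad \Omega^X=U^*\Omega^{u,\nu},\quad\text{where }\nu=U\one .$$
\end{theorem}

\begin{proof} We apply virtual localization \cite{gp}. A finite cover of $\C^\times$ acts on the domain of any fixed stable map. The irreducible components on which it acts trivially are those mapping to $X_0$. Call a maximal connected union of such components a \emph{core}, and call a marking \emph{free} if it does not lie on a core. A marking is free exactly when its cotangent line has non-zero weight, so this condition is open and closed in the fixed locus. Likewise a node joining a core to the rest of the curve has non-zero smoothing weight, and so persists in the fixed locus. Cutting at such a node factors the localization contribution into those of the two sides and the gluing term $\eta^{-1}/(-\psi-\psi')$. At an orbifold node the orders of the stabilizers are absorbed by the Chen-Ruan pairing, as in the splitting axiom. A core contributes the twisted virtual class of $X_0$.

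Let the superscript ``free'' select the fixed loci on which all the starred markings are free. Put
$$\epsilon=\tau+\la *_z\ra^{X,\free}_\tau,\qquad \ell(v)=v+\la v,*_z\ra_\tau^{X,\free},\qquad \Xi=\la *_z,*_{z'}\ra_\tau^{X,\free}.$$
These are power series in $z,z'$, because $\psi$ is invertible at a free marking. Let $u,\nu$ be associated to $\epsilon$ by (F1).

Consider the genus zero functions of $X$ with one starred marking. If that marking is not free, cut out the core containing it. The unmarked trees attached to the core, together with the insertions of $\tau$ on it, sum to the background $\epsilon$. By \eqref{twopt} and (F1),
\begin{align*}
zM^X\one&=z\one+\epsilon+\la *_z\ra_\epsilon=zM_u\nu,\\
M^Xv&=\ell(v)+\la\ell(v),*_z\ra_\epsilon=M_u[M_u^{-1}\ell(v)]_+ .
\end{align*}
Define $Uv=[M_u^{-1}\ell(v)]_+$. Then $M^X=M_uU$ and $\nu=U\one$. Since $M^X$ and $M_u$ preserve the pairing, $U$ is a frame. It intertwines the connections by \eqref{qde}.

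Next take two starred markings. Either they lie on the same core, or removing the cores containing them, with their unmarked trees, leaves a tree with two free ends. Hence
$$\Ed(M^X)=\Ed(M_u)+(M_u\otimes M_u)\big[(M_u^{-1}\otimes M_u^{-1})\Xi\big]_+ ,$$
where the truncation is in both variables. Substituting $M^X=M_uU$ gives
\begin{equation}\label{edge}
\big[(M_u^{-1}\otimes M_u^{-1})\Xi\big]_+=\Ed(U).
\end{equation}

Finally let $2g-2+n>0$. Any component that survives stabilization to $\Mb_{g,n}$ has finite automorphism group, and so lies in a core. Cut out the cores that contain a surviving component. Each remaining piece is a tree contracted by the stabilization. It is attached either at two points with no marking, or at one point with at most one marking. The chosen cores therefore form the vertices of a stable graph. Thus $\Omega^X_{g,n}(v_1,\ldots,v_n)$ is a sum over stable graphs with $\ell(v_i)$ at the legs, $\Xi$ at the edges, and twisted descendant classes of $X_0$ with background $\epsilon$ at the vertices. By Lemma \ref{anc} and \eqref{edge}, this sum is $U^*\Omega^{u,\nu}$.
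\end{proof}

\section{A Fano master space}

In this section we construct a Fano orbifold having $Z$ as a fixed component, and compute the restriction of its qde solution to $Z$.

\subsection{Construction}

For $i=1,\ldots,c$ let $P_i\to Y$ be the quotient stack
$$P_i=\big\{(\xi_{i1},\ldots,\xi_{i4})\in\cO_Y^{\oplus3}\oplus L_i\ \big|\ (\xi_{i1},\xi_{i2})\ne0,\ (\xi_{i3},\xi_{i4})\ne0\big\}/(\C^\times)^2,$$
where the four coordinates have weights $(1,0),(1,0),(0,1),(-1,2)$. Thus $P_i$ is a $\P(1,2)$-bundle over $Y\times\P^1$. Let $P$ be the fiber product of the $P_i$ over $Y$. The \emph{master space} is
$$X=\{\xi_{i1}\xi_{i4}=s_i\,\xi_{i3}^2,\ \ i=1,\ldots,c\}\subset P .$$
For $c=1$ it is the blow-up of $Y\times\P^1$ along $Z\times\{0\}$, with a square root taken along the proper transform of $Y\times\{0\}$. Let $\C^\times$ act with weight $1$ on each $\xi_{i1}$ and weight $-1$ on each $\xi_{i4}$. Let $D_{ij}$ be the equivariant class of $\{\xi_{ij}=0\}$, and $D_{i0}$ that of the $i$-th equation. Then
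\begin{equation}\label{divs}
D_{i1}=D_{i2}+\lambda,\qquad D_{i0}=D_{i1}+D_{i4}=2D_{i3}+L_i .
\end{equation}

\begin{proposition}\label{host} The stack $X$ is smooth and has the following properties.
\begin{enumerate}
\item[(a)] The classes $D_{i0}$ come from nef line bundles on the coarse space of $P$, and $c_1(X)$ is the restriction of an ample class on $P$.
\item[(b)] The locus $\{\xi_{i1}=\xi_{i4}=0\ \forall i\}\subset X$ is a fixed component isomorphic to $Z$. Its normal bundle has Chern roots $\lambda$ and $L_i-\lambda$, $i=1,\ldots,c$.
\item[(c)] The class $D_*=\sum_i(2D_{i3}-D_{i2})$ vanishes on $Z$ and has non-zero weight on every other fixed component.
\end{enumerate}
\end{proposition}

\begin{proof} If $(\xi_{i1},\xi_{i4})\ne0$, the $i$-th equation has non-zero derivative in one of these two variables. Otherwise $\xi_{i3}\neq0$ and $s_i=0$, and its differential is a non-zero multiple of $ds_i$. So smoothness follows from the transversality of the divisors.

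(a) The coarse space of $P_i$ is the bundle of lines in $L_i^{-1}\oplus\cO_{\P^1}(-1)$, and $D_{i0}$ is its relative $\cO(1)$. This is relatively ample, and it is nef because $L_i$ is nef. By adjunction and \eqref{divs},
$$c_1(X)=c_1(Y)+\sum_i(D_{i2}+D_{i3})=\Big(\frac12c_1(Y)+\sum_iD_{i2}\Big)+\frac12\sum_iD_{i0}.$$
The first summand is the pull-back of an ample class on $Y\times(\P^1)^c$, so the sum is ample.

(b), (c) At a fixed point of $X$, for each $i$ one of the following holds:
$$\xi_{i1}=\xi_{i4}=0,\qquad \xi_{i1}=\xi_{i3}=0,\qquad \xi_{i2}=0.$$
The non-vanishing coordinates give $D_{i2}=D_{i3}=0$, resp.\ $D_{i2}=D_{i4}=0$, resp.\ $D_{i1}=D_{i3}=0$. By \eqref{divs} the weight of $2D_{i3}-D_{i2}$ is $0$, resp.\ $\lambda$, resp.\ $\lambda$. If the first case holds for all $i$, the equations reduce to $s_1=\cdots=s_c=0$, and the $\xi_{i1},\xi_{i4}$ are normal coordinates.
\end{proof}

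A curve class $d$ in $P$ is recorded by its image $\beta$ in $Y$ and the numbers $m_i=D_{i2}\cdot d\in\Z$ and $n_i=D_{i3}\cdot d\in\frac12\Z$. Write
$$q^d=Q^\beta\prod_iy_i^{m_i}w_i^{n_i},\qquad \deg q^d=c_1(X)\cdot d.$$
From now on $\Lambda$ is the ring of formal series supported on the Mori cone of $P$. Let $\LL$ be its fraction field and $\KK=\Q(Q,y,w^{1/2})\subset\LL$ the field of rational functions. We embed $\FF$ in $\LL$ by
\begin{equation}\label{xvar}
x^\beta=Q^\beta\prod_i(y_i-1)^{-L_i\cdot\beta}.
\end{equation}
Then $\KK=\Q(x,y,w^{1/2})$, and $\partial_{p_a}$ extends $\theta_a$. The derivations $\partial_{D_{i3}}$ and $\partial_{D_{i2}}+\frac{y_i}{y_i-1}\partial_{L_i}$ annihilate $\FF$, and their common kernel in $\KK$ is $\Q(x)$. Hence
\begin{equation}\label{cap}
\KK\cap\FF=\Q(x).
\end{equation}

\subsection{The qde solution}

In the notation of \eqref{bracket} put
$$I_X=\sum_dq^dJ_{Y,\beta}\prod_{i=1}^c\frac{[D_{i0}]_d}{[D_{i1}]_d[D_{i2}]_d[D_{i3}]_d[D_{i4}]_d}\,\one_d .$$
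Here $\one_d$ is the unit class of the twisted sector on which $\xi_{i3}=0$ for those $i$ with $n_i\notin\Z$.

\begin{proposition}\label{poly} There is a background $\tau$, polynomial in $q$, for which $M^X\one=I_X$. For this background and homogeneous equivariant classes $v_i$, the class $\Omega^X_{g,n}(v_1,\ldots,v_n)$ is a polynomial in $q$ of degree at most $(g-1)\dim X+\sum\deg v_i$. In particular $\Omega^X$ and $\nabla^X$ are defined over $\KK$.
\end{proposition}

\begin{proof} We restore $\lambda$ during this proof and quote two genus zero theorems. The mirror theorem for toric stack bundles \cite{br}, \cite{jty} states that the series $zI_X$ with the numerators $[D_{i0}]_d$ omitted lies on the equivariant Givental cone of $P$. The quantum Lefschetz theorem \cite{cg}, \cite{ts}, \cite{ccit2} applies to the smooth zero locus of a regular section of a sum of nef line bundles pulled back from the coarse space. It states that inserting the factors $[D_{i0}]_d$ and restricting gives a point on the cone of the zero locus. By Proposition \ref{host}(a), $zI_X$ therefore lies on the equivariant cone of $X$.

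The series $I_X$ is homogeneous of degree zero, and $\deg q^d>0$ for $d\ne0$. So its expansion at $z=\infty$ is $\one+\tau/z+O(z^{-2})$, where $\tau$ is homogeneous of degree one and hence polynomial in $q$. A point of the cone is determined by its non-negative part, so $I_X=M^X\one$. Since $X$ is proper, $\Omega^X_{g,n}(v_1,\ldots,v_n)$ has coefficients in $H(\Mb_{g,n})[\lambda]$. It is homogeneous of total degree $(g-1)\dim X+\sum\deg v_i$, which bounds its degree in $q$.
\end{proof}

Set $\lambda=1$ again. Grade series in $z$ with values in $H(Z)$ by cohomological degree and $\deg z=1$, now treating the Novikov variables as scalars. A series has \emph{order at least $k$} if all its homogeneous components have degree at least $k$. Its component of degree $k$ is then called its \emph{leading term}. We use the same words for tensors and for classes on $\Mb_{g,n}$. Put $\rho=\prod_i(1-y_i)^{-1}$.

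\begin{lemma}\label{kummer} The series $e^{\sum y_i/z}I_X|_Z$ has order at least $0$, with leading term
$$\rho\,\prod_i(1-y_i)^{-L_i/z}\ I(x).$$
\end{lemma}

\begin{proof} Since $D_{i2}$ and $D_{i3}$ vanish on $Z$, only terms with $m_i,n_i\in\Z_{\ge0}$ contribute. The coefficient of $Q^\beta$ is $J_{Y,\beta}$ times a product over $i$. Drop the index $i$ and put $l=L\cdot\beta$ and $N=l+2n$. The corresponding factor is
$$\sum_{n\ge0}\frac{w^n}{n!z^n}\prod_{j=1}^N\frac{L+jz}{L-1+jz}\ \sum_{m\ge0}\frac{y^m}{m!z^m}\frac{\prod_{j=0}^{m-1}(L-1+(N-j)z)}{\prod_{j=1}^m(1+jz)} .$$
The inner sum is ${}_1F_1\big(\frac{1-L}z-N;\frac1z+1;-\frac yz\big)$. By Kummer's identity ${}_1F_1(a;b;-s)=e^{-s}{}_1F_1(b-a;b;s)$, it equals
$$e^{-y/z}\sum_{m\ge0}\frac{y^m}{m!}\prod_{j=1}^m\frac{N+j+L/z}{1+jz}.$$
The last sum has order at least $0$ and leading term $(1-y)^{-1-N-L/z}$. After removing $e^{-y/z}$, the $n$-th term of the outer sum has order at least $l+n$. So the leading term comes from $n=0$, and equals
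$$(1-y)^{-1-L/z}(y-1)^{-l}\prod_{j=1}^l(L+jz).$$
Since $J_{Y,\beta}$ is homogeneous of degree $-\sum_iL_i\cdot\beta$, the claim follows from \eqref{xvar}.
\end{proof}

\section{Rationality}

In this section we combine localization on the master space with Proposition \ref{poly}. The conclusion is that the Gromov-Witten classes of $Z$ become rational functions of $x$ after a change of frame.

\subsection{Leading terms}

Apply Theorem \ref{loc} to $X$ and $\tau$. Write $H=H(Z)\oplus H'$, where $H'$ comes from the fixed components other than $Z$. The theory $\Omega^{u,\nu}$ and the operators $M_u,\nabla^u_D$ are direct sums for this decomposition. Let $\nu_Z$ be the component of $\nu$ in $H(Z)$, and $u^0,u^1$ the components of $u$ in $H^0(Z),H^2(Z)$. Let $\Omega^Z$ be the untwisted theory of $Z$, with curves of class $\beta$ weighted by $e^{t\cdot\beta}$. Define
$$\widehat\Omega_{g,n}=I_0^{2-2g-n}\,\Omega^Z_{g,n}.$$
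This is a cohomological field theory over $\FF$ with unit $\omega$.

\begin{lemma}\label{lead}
\begin{enumerate}
\item[(a)] We have $u^0=-\sum_iy_i$, and $\nu_Z$ has leading term $\rho\,\omega$.
\item[(b)] For homogeneous $v_i\in H(Z)$, the class $\Omega^{u,\nu}_{g,n}(v_1,\ldots,v_n)$ has order at least $3g-3+\sum\deg v_i$, with leading term
$$(-1)^{c(1-g)}\rho^{2-2g-n}\,\widehat\Omega_{g,n}(v_1,\ldots,v_n).$$
The pairing $\eta$ on $H(Z)$ has leading term $(-1)^c$ times the Poincar\'e pairing.
\item[(c)] On $H(Z)$, the product $\star_u$ with a class of degree $k$ raises order by at least $k$. The operator $\nabla^u_{p_a}$ raises order by at least one, with leading term $z\theta_a+(\theta_at)\star_t$.
\end{enumerate}
\end{lemma}

\begin{proof} The virtual dimension of $\Mb_{g,n}(Z,\beta)$ is $n$. So $\Omega^Z_{g,n}(v_1,\ldots,v_n)$ has degree exactly $3g-3+\sum\deg v_i$. By Proposition \ref{host}(b) and Riemann-Roch, the twisting class is $(-1)^{c(1-g)+c_1(Y)\cdot\beta}$ plus terms of positive degree. Those terms raise the order, and so does any background insertion of degree greater than one. By the string equation, the same count shows that $e^{-u^0/z}M_u$ does not lower order on $H(Z)$.

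Now compare $M_u\nu_Z=I_X|_Z$ with Lemma \ref{kummer}. The $H^0(Z)$-components show that $\exp((u^0+\sum y_i)/z)$ is a ratio of units of $\Lambda[[z]]$. Hence $u^0=-\sum y_i$. The leading terms in $H^0(Z)$ and $H^2(Z)$ then show that $\nu_Z$ has leading term $\rho I_0\one$, which proves (a), and that
$$u^1=I_1/I_0-\sum_iL_i\log(1-y_i).$$
By \eqref{xvar},
$$(-1)^{c_1(Y)\cdot\beta}Q^\beta e^{u^1\cdot\beta}=e^{t\cdot\beta}.$$
So by the divisor equation the leading term of $\Omega^u_{g,n}$ is $(-1)^{c(1-g)}\Omega^Z_{g,n}$. The case $(g,n)=(0,3)$ gives (c), because $\partial_{p_a}u^0=0$ and $p_a+\partial_{p_a}u^1=\theta_at$.

The insertion $T$ has order at least one, with leading term $(1-\rho I_0)\psi\one$. By the dilaton equation, summing over these insertions multiplies the leading term of $\Omega^u_{g,n}$ by $(\rho I_0)^{2-2g-n}$. This proves (b).
\end{proof}

\subsection{Splitting the quantum connection}

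Decompositions of equivariant quantum $D$-modules along fixed components also appear in Iritani \cite{ir}. The point here is their field of definition. Write $H_\KK=H\otimes\KK$.

\begin{lemma}\label{split} There is a decomposition $U(H_\KK[[z]])=\cB\oplus\cB'$, where $\cB$ and $\cB'$ are the $\KK[[z]]$-spans of $\LL[[z]]$-bases of $H(Z)\otimes\LL[[z]]$ and $H'\otimes\LL[[z]]$. The pairing $\eta(v(-z),v'(z))$ takes values in $\KK[[z]]$ on both. The module $\cB$ contains $\nu_Z$ and is preserved by the $\nabla^u_{p_a}$.
\end{lemma}

\begin{proof} Put $\partial=\partial_{D_*}$ and write $\nabla^X_{D_*}=z\partial+A$. The matrix $A$ is defined over $\KK$, and $U(0)$ conjugates it to $(D_*+\partial u)\star_u$. Consider the scalar $s=\partial u^0=\sum y_i$, which lies in $\KK\cap\Lambda_+$. By Lemma \ref{lead}(c), the operator $(D_*+\partial u)\star_u-s$ is nilpotent on $H(Z)$. On $H'$ it is invertible, since by Proposition \ref{host}(c) it is invertible modulo $\Lambda_+$. So $H_\KK=H_1\oplus H_2$, where $H_1$ is the generalized $s$-eigenspace of $A$ and $H_2$ its invariant complement. Over $\LL$, the map $U(0)$ carries these summands to $H(Z)$ and $H'$.

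In an adapted $\KK$-basis, $\nabla^X_{D_*}=z\partial+\on{diag}(A_1,A_2)+z(N_{ij})$. The submodule $U^{-1}(H(Z)\otimes\LL[[z]])$ is the graph of a map $R\in z\on{Hom}(H_1,H_2)\otimes\LL[[z]]$. Its invariance under $\nabla^X_{D_*}$ is the equation
\begin{equation}\label{ricc}
RA_1-A_2R=z\,(\partial R+N_{21}+N_{22}R-RN_{11}-RN_{12}R).
\end{equation}
The operator $R\mapsto RA_1-A_2R$ is invertible, as $A_1$ and $A_2$ have no common eigenvalue. So \eqref{ricc} determines the coefficients of $R$ recursively, and they lie in $\KK$. The same holds with the two summands exchanged, which gives the decomposition. The other claims follow because the pairing, the connection $\nabla^X$ and the unit $\one=U^{-1}\nu$ are defined over $\KK$.
\end{proof}

\subsection{Rational frames}

For a word $\mu=a_1\ldots a_k$ in $\{1,\ldots,h\}$, of length $|\mu|=k$, put
$$\nu_\mu=\rho^{-1}\nabla^u_{p_{a_1}}\cdots\nabla^u_{p_{a_k}}\nu_Z\in\cB .$$
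By Lemma \ref{lead}, $\nu_\mu$ has order at least $k$. Its leading term $\omega_\mu(z)$ is the homogeneous element of degree $k$ with $\omega_\mu(1)=\nabla_{a_1}\cdots\nabla_{a_k}\omega$.

By \eqref{hyp} and hard Lefschetz, there is a set of words for which the monomials $p_{a_1}\cdots p_{a_k}$ form a basis of $H^\even(Z)$. Call these words \emph{basic}. Modulo $z$ and $\Lambda_+$, the element $\omega_\mu$ is the corresponding monomial. So the basic $\omega_\mu$ form a basis of $H^\even(Z)\otimes\FF[z]$, and the basic $\nu_\mu$ form a basis of the even part of $\cB$.

\begin{proposition}\label{pf} The basic $\omega_\mu(1)$ form a $\Q(x)$-basis of $\cV$, and the symplectic form takes values in $\Q(x)$ on $\cV$.
\end{proposition}

\begin{proof} For any word $\mu'$ write $\nu_{\mu'}=\sum c_\mu(z)\nu_\mu$, with $\mu$ basic and $c_\mu\in\KK[[z]]$. Since the basic $\omega_\mu$ are independent, each summand has order at least $|\mu'|$. Taking leading terms expresses $\omega_{\mu'}(1)$ in the basic $\omega_\mu(1)$ with coefficients in $\KK$. These coefficients also lie in $\FF$, hence in $\Q(x)$ by \eqref{cap}. Similarly $\langle\omega_\mu(1),\omega_{\mu'}(1)\rangle$ is, up to sign, the coefficient of $z^{|\mu|+|\mu'|-3}$ in $\eta(\nu_\mu(-z),\nu_{\mu'}(z))\in\KK[[z]]$.
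\end{proof}

Let $G$ be a symplectic automorphism of $H^\even(Z)\otimes\FF$ that does not raise degree. Then $z^{-\deg}Gz^{\deg}$, extended by the identity on $H^3(Z)$, is a degree-preserving frame for the Poincar\'e pairing. We denote it by the same letter.

From now on $G$ is the automorphism with
$$Gp_0=-\omega,\qquad Gp_a=\nabla_a\omega,$$
which maps $p^0,\ldots,p^h$ to the dual basis of $\cW$. It does not raise degree, because for $a\ge1$ the vector $Gp^a$ is orthogonal to $\omega$. By Proposition \ref{pf}, the frame $G$ maps $H^\even(Z)$ into the $\Q(x)[z]$-span of the basic $\omega_\mu$.

\begin{theorem}\label{cycles} {\rm (Rationality of Gromov-Witten classes)} The theory $\Omega^\rat=G^*\widehat\Omega$ has unit $\one$, and
$$\Omega^\rat_{g,n}(v_1,\ldots,v_n)\in H(\Mb_{g,n})\otimes\Q(x)\qquad\text{for all }v_i\in H^\even(Z).$$
\end{theorem}

\begin{proof} The unit is $\one$ since $G\one=\omega$. By the unit axiom we may assume $n\ge1$. We lift $G$ to a frame with values in $\cB\oplus\cB'$.

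Equip a copy of $H(Z)$ with $(-1)^c$ times the Poincar\'e pairing. Define an isomorphism $G_1:H(Z)\otimes\KK[[z]]\to\cB$ as follows. On the even part, replace each basic $\omega_\mu$ by $\nu_\mu$ in the expression for $G$. On the odd part, take any isomorphism that preserves the pairing modulo $z$. One exists because symplectic vector spaces of equal dimension over $\KK$ are isomorphic. Then $G_1$ does not lower order. Its leading term is $G$ on the even part, and a $z$-independent isometry on the odd part $H^3(Z)$. Choose also an even isomorphism $G_2:H''[[z]]\to\cB'$, for a super vector space $H''$ over $\KK$. Equip $H''$ with the pairing induced modulo $z$.

Let $G_3=G_1\oplus G_2$ and $\Pi=G_3(-z)^\dagger G_3(z)$, where $\dagger$ denotes the adjoint. By Lemma \ref{split}, $\Pi$ is block diagonal and defined over $\KK[[z]]$. On the first block $\Pi-1$ strictly raises order, by Lemma \ref{lead}(b). On the second it is divisible by $z$. So the binomial series $\Pi^{-1/2}$ converges. Since $\Pi(-z)^\dagger=\Pi(z)$, the map
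$$\widetilde G=G_3\,\Pi^{-1/2}$$
is a block diagonal frame. Its first block has the same leading term as $G_1$.

The frame $\Phi=U^{-1}\widetilde G$ is defined over $\KK$, and by Theorem \ref{loc},
\begin{equation}\label{key}
\Phi^*\Omega^X=\widetilde G^*\Omega^{u,\nu}.
\end{equation}
The left side is defined over $\KK$ by Proposition \ref{poly}. Evaluate the right side on homogeneous classes $v_1,\ldots,v_n\in H^\even(Z)$. Stable graphs are connected and $\widetilde G$ is block diagonal, so every vertex belongs to the summand for $Z$.

In that summand the edge tensor has order at least $2$, and gluing raises degree by one for each edge. So by Lemma \ref{lead}(b) each graph contributes a class of order at least $3g-3+\sum\deg v_i$. Its leading term is obtained by taking leading terms at all vertices, legs and edges. A $z$-independent isometry of $H^3(Z)$ contributes nothing to the edge tensor. The component of \eqref{key} of degree $3g-3+\sum\deg v_i$ is therefore
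\begin{equation}\label{comp}
(-1)^{c(1-g)}\rho^{2-2g-n}\,\Omega^\rat_{g,n}(v_1,\ldots,v_n).
\end{equation}
Since $\rho\in\KK$, the class $\Omega^\rat_{g,n}(v_1,\ldots,v_n)$ has coefficients in $\KK$. It also has coefficients in $\FF$, and \eqref{cap} completes the proof.
\end{proof}

\subsection{Bounds for the poles}

View $\KK$ as the function field of the projective space with affine coordinates $(x,y,w^{1/2})$. Call a matrix $\sum_kR_kz^k$ over $\KK[[z]]$ \emph{tame} if, for some effective divisor $\Delta$, the poles of $R_k$ are bounded by $(k+1)\Delta$ for all $k$. Sums, products and derivatives of tame matrices are tame.

\begin{lemma}\label{tame} The frame $\Phi$ in \eqref{key} may be chosen to be tame.
\end{lemma}

\begin{proof} Suppose that $R$ is divisible by $z$ and satisfies
\begin{equation}\label{fix}
R=z\big(b_0+b_1(R)+b_2(\partial R)\big)+b_3(R,R),
\end{equation}
where $b_0$ is tame, $b_1,b_2$ are tame linear maps and $b_3$ is a tame bilinear map. Choose $\Delta$ that works for all the $b_i$. Enlarge it so that $\partial$ takes functions with poles bounded by $k\Delta$ to functions with poles bounded by $(k+1)\Delta$. By induction on $k$, the poles of $R_k$ are bounded by $(2k-1)\Delta$. So $R$ is tame.

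Equation \eqref{ricc} can be put in the form \eqref{fix}. So can the equation for the non-constant part of the inverse of a tame matrix. Hence the projections of $H_\KK[[z]]$ onto $U^{-1}\cB$ and $U^{-1}\cB'$ are tame, and so are the vectors $U^{-1}\nu_\mu$. For the odd part of $\cB$ and for $\cB'$ use bases obtained by projecting vectors of $H_\KK$. Then $U^{-1}G_3$ and $\Pi$ are tame. Finally $R=\Pi^{1/2}-\Pi(0)^{1/2}$ satisfies
$$\Pi(0)^{1/2}R+R\,\Pi(0)^{1/2}=\Pi-\Pi(0)-R^2.$$
This too can be put in the form \eqref{fix}, since $\Pi(0)^{1/2}$ is unipotent.
\end{proof}

\begin{corollary}\label{bound} There exist a non-zero polynomial $\delta(x)$ and an integer $m$ such that, for all $g\ge2$, the function $\delta^{g-1}\int_{\Mb_g}\Omega^\rat_{g,0}$ is a polynomial of degree at most $m(g-1)$.
\end{corollary}

\begin{proof} By the dilaton equation it suffices to bound the poles of $\Omega^\rat_{g,1}(\one)$. Consider the graph sum for $(\Phi^*\Omega^X)_{g,1}(\one)$. In a non-zero term, the number of edges plus the total power of $\psi$-classes is at most $3g-2$. By Lemma \ref{tame}, the edges and the leg together have poles bounded by $O(g)\Delta$, for a divisor $\Delta$ independent of $g$. By Proposition \ref{poly}, the product of the vertex terms is a polynomial in $q$ of degree $O(g)$. After enlarging $\Delta$, the poles of \eqref{comp} are therefore bounded by $O(g)\Delta$. Now fix general values of $y$ and $w^{1/2}$.
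\end{proof}

\section{Feynman rules}

In this section we identify the graph sum defining $\Omega^\rat$ with the Feynman sum \eqref{fsum}, and prove the theorems of the introduction. For the quintic, the corresponding comparison of two graph sums, including the shift of $\chi/24$ by one, is in \cite{cgl2}.

\subsection{Theories of threefold type}

Say that a theory $\Omega$ on $H(Z)$, with the Poincar\'e pairing, is of \emph{threefold type} if it has unit $\one$ and $\Omega_{g,n}(v_1,\ldots,v_n)$ has degree $3g-3+\sum\deg v_i$. This property is preserved by degree-preserving frames that fix $\one$. The integral of such a class against $\psi$-classes vanishes unless the insertions, including the $\psi$-classes, have total degree $n$. Put
$$\Omega_{g;a_1\ldots a_n}=\int_{\Mb_{g,n}}\Omega_{g,n}(p_{a_1},\ldots,p_{a_n}),\qquad a_i\ge1,$$
and extend to the index $0$ by the rules \eqref{dil}. Thus $\Omega^Z_{g;A}=F_{g;A}$. By the gluing axiom, $\Omega_{1,1}(\one)$ is the superdimension $\chi$. So by the dilaton equation, inserting $\psi\one$ obeys the rules \eqref{dil} with $\chi/24$ in place of $\chi/24-1$.

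For a symmetric matrix $E=(E^{ij})_{0\le i,j\le h}$ and a vector $K=(K_a)$, define symplectic automorphisms
\begin{align*}
G_E&:\quad p^i\mapsto p^i+\textstyle\sum_jE^{ij}p_j,\\
N_K&:\quad p_a\mapsto p_a+K_ap_0,\qquad p^0\mapsto p^0-\textstyle\sum_aK_ap^a,
\end{align*}
each fixing the other basis vectors. We regard them as frames. In the next two lemmas $E$ and $K$ are indeterminates and $\Omega$ is of threefold type.

\begin{lemma}\label{feyn} The quantities $(G_E^*\Omega)_{g;A}$ satisfy \eqref{heat}, with $E$ in place of $S$. They are given by the sum over labelled stable graphs of genus $g$ with legs $A$, vertices $\Omega_{g(v);A(v)}$ and edges $E^{ij}$, as in \eqref{fsum}.
\end{lemma}

\begin{proof} Put $\Omega'=G_E^*\Omega$, and suppose first that $A$ contains no zero. We have $G_{E+E'}=G_EG_{E'}$ and $G_Ep_a=p_a$. So $d\Omega'_{g;A}$ is a sum over graphs with one edge and vertices $\Omega'$. At $z=-\psi$, $z'=-\psi'$ the edge tensor is
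\begin{multline*}
\sum_{a,b\ge1}dE^{ab}\,p_a\otimes p_b+\sum_{a\ge1}dE^{0a}(\psi-\psi')(\one\otimes p_a-p_a\otimes\one)\\
-dE^{00}(\psi^2-\psi\psi'+\psi'^2)\,\one\otimes\one .
\end{multline*}
The terms in which both half-edges carry $p_a$ or $\psi\one$ give the right side of \eqref{heat}, except that $\chi/24$ appears in place of $\chi/24-1$. The other terms are
$$-\sum_{a\ge1}dE^{0a}(\one\otimes\psi'p_a+\psi p_a\otimes\one)-dE^{00}(\psi^2+\psi'^2)\,\one\otimes\one.$$
On a separating edge they contribute zero, for reasons of degree. On a non-separating edge, by the string equation, they contribute
$$-\sum_{j=0}^h\Omega'_{g-1;Aj}\,dE^{0j},$$
with the index $0$ standing for $\psi\one$. This is the change in the separating terms of \eqref{heat} caused by lowering $\Omega'_{1;0}$ from $\chi/24$ to $\chi/24-1$. That proves \eqref{heat} in all cases but one, the coefficient of $dE^{00}$ for $(g,A)=(2,\emptyset)$, where $\chi$ occurs more than once. In that case, with $s=\chi/24$, the required identity is
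$$\tfrac12(s+s^2)-s=\tfrac12\big((s-1)+(s-1)^2\big).$$

The labelled graph sums also satisfy \eqref{heat}, since differentiating cuts an edge. They satisfy \eqref{dil} as well. Indeed, a leg labelled $0$ at a vertex $v$ gives the factor $2g(v)-2+|A(v)|$, these factors add up to $2g-2+|A|$, and a trivalent genus zero vertex with a label $0$ vanishes. The two families agree at $E=0$, hence everywhere by induction on $3g-3+|A|$.
\end{proof}

\begin{lemma}\label{kdep} For $g\ge2$ we have $(N_K^*\Omega)_{g;\emptyset}=\Omega_{g;\emptyset}$. Moreover
$$(N_K^*\Omega)_{1;a}=\Omega_{1;a}+\Big(\frac\chi{24}-1\Big)K_a.$$
\end{lemma}

\begin{proof} The edge tensor is $-\sum_aK_a(\one\otimes p^a+p^a\otimes\one)$. In a graph with an edge and no legs, all insertions have degree $0$ or $2$ and carry no $\psi$-class, and some vertex has an insertion $\one$. By the unit axiom, the integral at that vertex vanishes unless it is trivalent of genus zero. In that case it vanishes because the degrees cannot add up to $3$. For $(g,n)=(1,1)$, the leg $p_a+K_a\psi\one$ contributes $\Omega_{1;a}+K_a\chi/24$ and the loop contributes $-K_a$.
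\end{proof}

\subsection{Proofs of the main results}

Now let $E,S,K$ take their values in $\FF$ from the introduction. Let $G_0$ be the degree-preserving symplectic automorphism with $G_0p_i=e_i$. Since $\nabla_a\omega=e_a+K_ae_0$, the definition \eqref{prop} of the propagators gives
\begin{equation}\label{factor}
G=G_EG_0N_K=G_0G_S^{-1}N_K .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}] The theory $G_0^*G_E^*\widehat\Omega$ is of threefold type, and $G_0$ is independent of $z$. By \eqref{factor} and Lemmas \ref{kdep} and \ref{feyn},
$$\int_{\Mb_g}\Omega^\rat_{g,0}=\int_{\Mb_g}(G_E^*\widehat\Omega)_{g,0}=I_0^{2-2g}(G_E^*\Omega^Z)_{g;\emptyset}=f_g.$$
Parts (a) and (b) now follow from Theorem \ref{cycles} and Corollary \ref{bound}. By (b), $f_g$ lies in a vector space of dimension $O(g^h)$. Once the lower genus terms of \eqref{fsum} are known, it is therefore determined by $O(g^h)$ coefficients of $F_g$.
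\end{proof}

\begin{proof}[Proof of Theorem \ref{hae}] Treating $S$ and $K$ as indeterminates, define
$$P_{g;A}(S,K)=\big(G_S^*\,N_{-K}^*\,\Omega^\rat\big)_{g;A}.$$
Only even insertions occur in these graph sums, so by Theorem \ref{cycles} the coefficients lie in $\Q(x)$. A monomial of weight $k$ is accompanied by a class of degree at least $k$ on $\Mb_{g,|A|}$, which gives the degree bound. By \eqref{factor} we have $GN_{-K}G_S=G_0$. So $P_{g;A}$ specializes to $(G_0^*\widehat\Omega)_{g;A}=\cF_{g;A}$.

Equation \eqref{heat} is Lemma \ref{feyn}, and \eqref{gone} follows from Lemmas \ref{feyn} and \ref{kdep}. Next, $N_{-K}G_S=G_{\tilde S}N_{-K}$, where $\tilde S$ is the matrix of $S$ in the basis $e_0,\,e_a+K_ae_0$. By Lemma \ref{kdep}, $P_{g;\emptyset}=(G_{\tilde S}^*\Omega^\rat)_{g;\emptyset}$ for $g\geq 2$.

It remains to prove closure under differentiation. Write $G=G_0N$ with $N=G_S^{-1}N_K$. This matrix is unipotent, and its entries generate the ring $\Q(x)[S,K]\subset\FF$. By Proposition \ref{pf}, $\nabla_aG=GA_a$ for a matrix $A_a$ over $\Q(x)$. Equivalently,
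$$(\theta_aN)N^{-1}+G_0^{-1}\theta_aG_0+G_0^{-1}\big((\theta_at)\star_t\big)G_0=NA_aN^{-1}.$$
The three terms on the left lower, preserve and raise degree, respectively. So each of them has entries in $\Q(x)[S,K]$, and the same follows for $\theta_aN$.
\end{proof}

\end{document}
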